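\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\G{\mathcal G}\def\L{\mathcal L}\def\En{\mathcal E}
\def\om{\omega}\def\ga{\gamma}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The swelling of dense planar polymers with crossings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study fully packed trails on $\Z^d$, a lattice model of a polymer melt. In dimension two each crossing has a weight $p$. Without crossings, the mean square end-to-end distance of a trail equals its mean length. It has been predicted that any positive crossing weight changes the universality class and makes the ratio of these two quantities diverge logarithmically. We prove the divergence for every $p\in(0,1]$: in a box of side $L$ the ratio is at least $(\log L)^\kappa$, for an absolute constant $\kappa>0$. For uniform packings, which are the excursions of a uniform Euler tour, the result holds for arbitrary positions of the chain ends, and we show that the ratio is bounded when $d\ge3$. We do not reach the predicted value $\kappa=1$.
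\end{abstract}
\maketitle

\section{Introduction}

\subsection{Trail packings}
Let $\Lambda$ be a finite nonempty subset of $\Z^d$, $d\ge2$. Denote by $E$ the set of edges with at least one end in $\Lambda$, and by $\partial E$ the set of those with exactly one. At each $x\in\Lambda$, divide the $2d$ incident edges into pairs. Following the pairs decomposes $E$ into trails, that is, paths which repeat no edge. We call the decomposition a \emph{packing} if it contains no closed loop, so that every trail joins two points outside $\Lambda$. A packing has $|\partial E|/2$ trails, and their mean length is
$$N=2|E|/|\partial E|.$$
For the box $\Lambda_L=\{1,\dots,L\}^2$ we have $N=L+1$. Removing points from a box creates chain ends in the bulk.

When $d=2$, one of the three pairings at a vertex is a crossing. For $p\in[0,1]$ we give a packing a probability proportional to $p^{\#\text{crossings}}$. When $d\ge3$ we take the uniform measure and set $p=1$. If the complement of $\Lambda$ is glued into one vertex $\partial$, the uniform packing is the set of excursions from $\partial$ of a uniform Euler tour.

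\subsection{The swelling ratio}
Let $\mathsf r(s)$ be the vector joining the two ends of a trail $s$, and set
$$\rho_p(\Lambda)=\frac1{|E|}\,\E\sum_s|\mathsf r(s)|^2 .$$
This is the mean square end-to-end distance divided by the mean length. It would equal $1$ if the trails were simple random walks. The question is whether it remains bounded as $N\to\infty$.

\subsection{Motivation from polymer physics}
According to Flory's hypothesis, excluded volume is screened in a melt, so that $\rho$ should be bounded. Dimension two is the marginal case, and there the answer is expected to depend on crossings.

For $p=0$ the trails are contours of spanning trees, and with suitable boundary conditions the scaling limit is SLE$_8$ \cite{LSW}. For chains which may cross, a logarithmic swelling was predicted by Petschek and Pfeuty \cite{PP} and by Semenov and Johner \cite{SJ}, and it is seen in simulations \cite{Cav}. Jacobsen, Read and Saleur \cite{JRS} considered precisely the weights above. They argued that every $p>0$ drives the model to a Goldstone phase, whose stiffness grows like $\log L$. The evidence comes from perturbation theory, from transfer matrices, and from the Bethe ansatz at $p=1/2$ \cite{MNR}. Crossings which preserve a fixed orientation of the lattice should not have this effect \cite{CJRS}. We know of no published proof that $\rho_p$ is unbounded, for any $p$.

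The closest rigorous results concern diffusion in a divergence-free drift. Logarithmic superdiffusivity is known for the curl of the Gaussian free field \cite{TV,CHT} and for sums of independent layers \cite{ABK}. Diffusivity is known under an $H_{-1}$ condition \cite{KT}. We also work with a divergence-free drift. Its law, however, is weighted by the determinant of the generator itself, and we have no independence or mixing estimate for it.

\subsection{The random walk attached to a packing}
Let $p>0$. Given a planar packing, declare each non-crossing vertex of $\Lambda$ \emph{frozen}, independently with probability $1-p$. Split each frozen vertex into two vertices of degree $2$, according to its pairing. This turns $\Z^2$ into a plane graph $\G$ with the same edges, each vertex of which lies over a lattice point. If $p=1$, then $\G=\Z^d$. At a vertex which is not frozen, all three pairings have weight $p$. Hence, given $\G$, the packing is uniform among the packings of $\G$.

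Orient the trails by independent fair coins, and let $\om$ be the resulting orientation of $E$. Let $V$ consist of the vertices over $\Lambda$, together with $\partial$. Then $\om$ is Eulerian on $V$: in-degree and out-degree have a common value $d_x$ at each $x$. Write $x\to y$ for an edge of $\om$, put $\nabla_{xy}f=f(y)-f(x)$, and set
$$\L f(x)=\sum_{x\to y}\nabla_{xy}f,\qquad \En(f,g)=\sum_{e\in E}\nabla_ef\cdot\nabla_eg,\qquad \En(f)=\En(f,f).$$
The \emph{walk} follows a uniformly chosen outgoing edge at each step. The transpose $\L^*$ corresponds to the opposite orientation, and defines the \emph{reversed walk}. A function is harmonic where $\L f=0$, and coharmonic where $\L^*f=0$. For functions on $V$,
\begin{equation}\label{green}
\En(f,g)=-\langle f,\L g\rangle-\langle g,\L f\rangle .
\end{equation}
By the \emph{excursions} we mean one walk started along each edge leaving $\partial$, and stopped on its return. Since $\om$ is Eulerian, together they cross each edge of $E$ once on average.

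\section{Statement of the results}

\subsection{Law of the orientation and reversal of cycles}\label{s-law}
For $R\subset V$, let $F_\om(R)$ be the determinant of $-\L$ restricted to $V\setminus R$. It counts the spanning forests directed towards $R$. The rows and columns of $\L$ sum to zero, so $F_\om=F_\om(\{o\})>0$ does not depend on $o$.

Cycles are always oriented and simple. We set $w_\om(\ga)=F_\om(\ga)/F_\om$ if $\ga$ is a cycle of $\om$, and $w_\om(\ga)=0$ otherwise. We write $\bar\ga$ for the reversed cycle, and $\om^\ga$ for the orientation obtained by reversing $\ga$.

\begin{proposition}\label{law}
Condition on $\G$.

{\bf(i)} An Eulerian orientation $\om$ has probability proportional to $F_\om$.

{\bf(ii)} Let $u$ be the $\R^d$-valued function which is harmonic over $\Lambda$ and satisfies $u(x)=x$ for $x\notin\Lambda$. Then
$$\E\Big(\sum_s|\mathsf r(s)|^2\,\Big|\,\G,\om\Big)=\En(u).$$

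{\bf(iii)} If $\ga$ is a cycle of $\om$ and $R$ contains its vertices, then $F_{\om^\ga}(R)=F_\om(R)$. In particular,
\begin{equation}\label{rev}
\P(\om\mid\G)\,w_\om(\ga)=\P(\om^\ga\mid\G)\,w_{\om^\ga}(\bar\ga).
\end{equation}
\end{proposition}

\begin{remark}
Part (i) is the BEST theorem \cite{BEST}, and the $w_\om(\ga)$ are the classical cycle weights of a Markov chain \cite{Kal}. An invariance under reversal of cycles is also the basic tool for Dirichlet environments \cite{ST}.
\end{remark}

\begin{corollary}\label{cor}
For every $\Lambda$ we have $\rho_1(\Lambda)\ge1$. If $d=2$, then $\rho_0(\Lambda)=1$.
\end{corollary}

\subsection{Asymptotics of the swelling ratio}

\begin{theorem}\label{main}
Let $d=2$. There is an absolute constant $\kappa>0$ with the following properties.

{\bf(i)} For every $p\in(0,1]$ and all $L\ge L_0(p)$,
$$\rho_p(\Lambda_L)\ge(\log L)^\kappa .$$

{\bf(ii)} There is $N_0$ such that $\rho_1(\Lambda)\ge(\log N)^\kappa$ for every finite $\Lambda\subset\Z^2$ with $N\ge N_0$.
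\end{theorem}

\begin{theorem}\label{high}
If $d\ge3$, then $\rho_1(\Lambda)\le C(d)$ for every finite $\Lambda\subset\Z^d$.
\end{theorem}

\begin{remark}
Part (ii) is uniform in the volume, so it applies to a melt with a small positive density of chain ends, however they are placed. Thus, at the level of chain sizes, Flory's hypothesis holds for uniform packings if and only if $d\ge3$.
\end{remark}

\begin{remark}
The predicted order in dimension two is $\log N$, while our exponent $\kappa$ is small. We prove no upper bound in that dimension, and we do not treat $p>1$.
\end{remark}

\section{Proof of the results of Section \ref{s-law}}

\begin{proof}[Proof of Proposition \ref{law}]
Fix $\om$. At each vertex over $\Lambda$, choose independently a uniform bijection from the incoming to the outgoing edges. Let $\Pi$ be the $E\times E$ matrix sending an edge to its successor, with zero rows for the edges entering $\partial$. Its mean $K$ is the transition matrix of the walk, seen on edges.

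Every minor of $\Pi$ has as mean the corresponding minor of $K$. This is clear if its rows belong to different vertices, since they are then independent. If two rows belong to one vertex, they are exchangeable in $\Pi$ and equal in $K$, so both quantities vanish. Therefore $\det(M-\Pi)$ has mean $\det(M-K)$, for every matrix $M$.

Now $\det(I-\Pi)$ is the indicator that there is no closed loop. The number of oriented packings inducing $\om$ is thus
$$\det(I-K)\prod_{x\ne\partial}d_x!=F_\om\prod_{x\ne\partial}(d_x-1)!,$$
which proves (i).

Let $e$ leave $\partial$ and $f$ enter $\partial$, and subtract $1$ from the entry $(f,e)$ of $I-\Pi$. The determinant becomes the indicator that there is no closed loop and that the trail starting with $e$ does not end with $f$. Its mean is $\det(I-K)\big(1-(I-K)^{-1}_{e,f}\big)$. Hence, given $\om$, the trail starting with $e$ has the same exit distribution as the excursion starting with $e$. After the first step, $u$ is a martingale along an excursion. Summing its squared increments over all the excursions gives (ii).

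Reversing $\ga$ changes neither the degrees nor the edges with both ends outside $R$. This gives (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The identity map minimizes $\En$ among the functions with its boundary values, so $\En(u)\ge|E|$ when $\G=\Z^d$.

In $\Z^2$, orient the horizontal edges from even to odd vertices, and the vertical edges from odd to even vertices. The packings compatible with this orientation are exactly the non-crossing ones. The identity map is harmonic for it, so Proposition \ref{law}(ii) gives $\rho_0=1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s-main}

The idea is that if $\En(u)$ is small, then $\om$ looks like a homogeneous conductor on many successive scales. On the other hand, reversing one large cycle destroys homogeneity on its scale, at a cost controlled by \eqref{rev}.

Assume that $p=1$ or $\Lambda=\Lambda_L$, and that $N$ is large. Put $n=|\Lambda|$ and $A=(\log N)^\kappa$, and suppose for a contradiction that $\rho_p(\Lambda)\le A$. Set $B=A^3$, let $b$ be the least twentieth power exceeding $B^{C_0}$, and let $k=b^{34}$. Here $C_0$ is a large absolute constant. We then take $\kappa$ so small that $b^k\le N^{1/8}$ for large $N$. Constants $c,C$ may depend on $p$, except when they are exponents of $B$ or $b$.

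Consider nested tilings of $\Z^2$ by squares of side $s_0b^j$, $0\le j\le k$, where $s_0=\lfloor N^{1/8}\rfloor$. We call $j$ the level. The \emph{cells} of a square of level $j\ge1$ are its $b^2$ subsquares of level $j-1$. Let $\Omega_0$ be the union of the squares of level $k$ contained in $\Lambda$. Let $\Omega$ be the union of those which meet $\Lambda$ and of the squares touching them. Since $|\partial E|\le8n/N$,
\begin{equation}\label{layer}
|\Omega\setminus\Omega_0|\le CN^{-1/2}n .
\end{equation}

Choose one vertex of $\G$ over each lattice point, so that a function $f$ on $\G$ defines a function on $\Z^2$. We use the following notation.
\begin{itemize}
\item $Df(x)=(f(x+e_i)-f(x))_{i=1,2}$ is the lattice gradient.
\item $[f](x)$ is the absolute difference between the values over $x$. It is zero if $x$ is not frozen.
\item For $f$ with values in $\R^2$, $a_f(x)$ is the sum of $\nabla_ef\otimes\nabla_ef$ over the two edges $e=\{x,x+e_i\}$ of $\G$.
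\item $\En_q(f)$ is the sum of $|\nabla_ef|^2$ over these edges for $x\in q$, and $\langle\cdot\rangle_q$ is the average over $q$.
\item $t_x\ge4$ is the largest perimeter of a face of $\G$ incident with a vertex over $x$.
\end{itemize}
The next lemma is proved in Section \ref{s-faces}. For $p=1$ it follows at once from the inequalities of Markov and Cauchy--Schwarz.

\begin{lemma}\label{faces}
With probability at least $1/2$,
\begin{equation}\label{energy}
\sum_{x\in\Omega}t_x^2\tr a_u(x)\le CAn ,
\end{equation}
and $\G$ is \emph{regular} in the following sense. For every function $f$, and every square $q$ of side $s$ which is a union of squares of level $0$,
\begin{equation}\label{reg}
\sum_{x\in q}\big(|Df(x)|+[f](x)\big)\le Cs\,\En_{3q}(f)^{1/2}.
\end{equation}
\end{lemma}

Here $3q$ is the concentric square of side $3s$. If $\G$ is regular, \eqref{reg} shows that $f$ has oscillation at most $C\En_{5q}(f)^{1/2}$ over one of the square circuits in $3q\setminus2q$. By the maximum principle, as in the Courant--Lebesgue lemma,
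\begin{equation}\label{osc}
\osc_{2q}f\le C\En_{5q}(f)^{1/2}\quad\text{if $f$ is harmonic or coharmonic over $3q$.}
\end{equation}

\begin{definition}
A square $Q\subset\Lambda$ of level $j\ge1$ is \emph{good} if there are an $\R^2$-valued function $v$, harmonic over $Q$, and a symmetric matrix $\mathsf a$, such that $\langle t^2\tr a_v\rangle_Q\le B$ and, for every cell $q$ of $Q$,
$$|\langle Dv\rangle_q-I|\le1/b,\qquad|\langle a_v\rangle_q-\mathsf a|\le1/b .$$
\end{definition}

Given $\G$, this property depends only on the orientation of the edges meeting $Q$. Let $U_i$ be the set of points of $\Omega_0$ whose squares of levels $i+1,\dots,i+b^2$ are all good. The next two propositions are proved in Sections \ref{s-many} and \ref{s-flip}.

\begin{proposition}\label{many}
If $\G$ is regular and \eqref{energy} holds, then $|U_i|\ge e^{-CA}n$ for some $i\le k-b^2$.
\end{proposition}

\begin{proposition}\label{few}
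Let $\G$ be regular, let $Q\subset\Lambda$ have level $j\ge1$, and let $q_0$ be one of its cells. Given $\G$ and the orientation of the edges meeting $q_0$, the probability that $Q$ is good is at most $1-1/b$.
\end{proposition}

Apply Proposition \ref{few} successively to the nested squares containing a point. For regular $\G$ it gives $\E(|U_i|\mid\G)\le n(1-1/b)^{b^2}\le ne^{-b}$. Lemma \ref{faces} and Proposition \ref{many} then imply
$$\tfrac12e^{-CA}\le b^{34}e^{-b}.$$
This is false for large $N$, since $b\ge A^3$, and Theorem \ref{main} follows.

\section{Proof of Proposition \ref{many}}\label{s-many}

We identify functions on $\Z^2$ with step functions on $\R^2$. Let $M_j$ be the average of $Du$ over the squares of level $j$. Define $\alpha_j$ in the same way when $\alpha$ is one of the four nonnegative functions
$$(a_u)_{11},\qquad(a_u)_{22},\qquad(1,1)\,a_u\,(1,1)^{T},\qquad\alpha^*=t^2\tr a_u .$$
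The first three determine $a_u$, and $\alpha^*$ dominates them. By \eqref{energy} and \eqref{reg}, the averages of $|Du|$ at level $0$ have squared norm at most $CAn$ in $L^2(\Omega)$.

\emph{Step 1: choice of the scales.} We use a pigeonhole argument, as is usual in homogenization (see for instance \cite{ABK}). Let $T=e^{C_2A}$ with $C_2$ large. Define $\Psi$ by $\Psi(0)=\Psi'(0)=0$ and $\Psi''(s)=\mathbf 1_{s\le T}/(1+s)$, and put
$$\Psi(s|s')=\Psi(s)-\Psi(s')-\Psi'(s')(s-s')\ge0.$$
If $1\le S\le T/3$, then $\Psi''\ge1/(4S)$ on $[0,3S]$. Hence
\begin{equation}\label{breg}
\Psi(s|s')\ge\frac{\min(|s-s'|,S)^2}{8S}\quad\text{when }\min(s,s')\le2S .
\end{equation}
On a square $Q$ of level $j$, let $\delta_j$ be the average over its cells $q$ of
$$|\langle Du\rangle_q-\langle Du\rangle_Q|^2+\sum_\alpha\Psi\big(\langle\alpha\rangle_q\,\big|\,\langle\alpha\rangle_Q\big).$$
The integrals of the $\delta_j$ telescope, and $0\le\Psi(s)\le s\log(1+T)$. Thus $\sum_j\int_\Omega\delta_j\le CA^2n$. So there is $2\le i\le k-b^2$ such that $\delta=\sum_{j=i-1}^{i+b^2}\delta_j$ satisfies
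\begin{equation}\label{pigeon}
\int_\Omega\delta\le CA^2b^{-32}n .
\end{equation}

\emph{Step 2: points where the gradient is nondegenerate.} Let $\beta$ be a smooth mollifier at the scale of level $i-1$. Set $G=\beta*(u-\mathrm{id})$ and $W=I+\nabla G$. The function $G$ is supported in $\Omega$, and $\int|\nabla G|^2\le CAn$.

We compare $W$ successively with $\beta*M_{i-2}$, $\beta*M_i$ and $M_i$ in $L^2$. The first squared error is at most $CAn/b^2$, because $\beta$ varies by $O(\|\beta\|_\infty/b)$ over a square of level $i-2$. The second is bounded by \eqref{pigeon}. The third comes from a fraction $O(1/b)$ of each square of level $i$. Therefore
\begin{equation}\label{WM}
\int_\Omega|W-M_i|^2\le CAn/b .
\end{equation}

We now use Lipschitz truncation \cite{AF}: a smooth function is $C\lambda$-Lipschitz outside the set $Z_\lambda$ where the Hardy--Littlewood maximal function of its gradient exceeds $\lambda$. For $G$, the maximal inequality gives $\sum_{l\ge0}4^l|Z_{2^l}|\le CAn$. So for any fixed $\eta>0$ there is $1\le\lambda\le e^{CA/\eta}$ with $\lambda^2|Z_\lambda|\le\eta n$.

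Extend $G$ from the complement of $Z_\lambda$ to a $C\lambda$-Lipschitz function $\tilde G$. It has compact support, so $\int(\det(I+\nabla\tilde G)-1)=0$. Almost everywhere outside $Z_\lambda$ we have $I+\nabla\tilde G=W$ and $|W|\le C\lambda$. Taking $\eta$ small and using \eqref{layer}, we obtain
$$\int_{\Omega_0\setminus Z_\lambda}\det W\ge n/2 .$$

Let $U$ be the set of points of $\Omega_0\setminus Z_\lambda$ at which
\begin{equation}\label{select}
\det W\ge\frac{1+|W|^2+\alpha_i^*}{C_1A}+\sqrt b\,|W-M_i|^2+b^{30}\delta .
\end{equation}
For $C_1$ large, the right side has integral at most $n/4$, by \eqref{energy}, \eqref{pigeon} and \eqref{WM}. Hence $\int_U\det W\ge n/4$. Since $\det W\le C\lambda^2$ on $U$, we get $|U|\ge e^{-CA}n$.

\emph{Step 3: $U\subset U_i$.} Fix a point of $U$, and put $J=\det W$ and $S=C_1AJ$. Then $1\le S\le T/3$ if $C_2$ is large, and $\alpha_i\le S$ for each of the four functions. The least singular value of $W$ is at least $J/|W|\ge(J/C_1A)^{1/2}$.

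Let $Q$ be the square of level $j$ containing our point, where $i<j\le i+b^2$. By \eqref{select}, \eqref{breg} and induction on $j$, all its cells satisfy
$$|\langle Du\rangle_q-\langle Du\rangle_Q|\le b^{-14}J^{1/2},\qquad|\langle\alpha\rangle_q-\langle\alpha\rangle_Q|\le b^{-13}J .$$
For the second bound, apply \eqref{breg} first to the cell containing the point. This gives $\langle\alpha\rangle_Q\le S+(j-i)b^{-13}J\le2S$, so that \eqref{breg} applies to the other cells too.

It follows that $M=\langle Du\rangle_Q$ satisfies $|M-W|\le2b^{-1/4}J^{1/2}$, and hence $|M^{-1}|^2\le CA/J$. Take $v=M^{-1}u$ and $\mathsf a=\langle a_v\rangle_Q$. Both conditions on the cells hold, and $\langle t^2\tr a_v\rangle_Q\le CA^2\le B$. So $Q$ is good. \qed

\section{Reversing a cycle in a good square: proof of Proposition \ref{few}}\label{s-flip}

Divide all positions, and the functions $v$, by the side of $Q$, so that $Q=[0,1]^2$. Let $x_0$ be a lattice point nearest to $(\frac14,\frac12)$ or to $(\frac34,\frac12)$, chosen so that the disc $\mathsf D=\{|x-x_0|\le\frac15\}$ meets no edge touching $q_0$. Let $\Gamma$ be the set of cycles of $\G$ which surround $x_0$ and lie in the annulus
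$$1/B\le|x-x_0|\le1/20 .$$
This set does not depend on $\om$. Write $w_\om(\Gamma)=\sum_{\ga\in\Gamma}w_\om(\ga)$.

\begin{lemma}\label{flip}
Suppose that $Q$ is good for $\om$. Then

{\bf(i)} $w_\om(\Gamma)\ge B^{-C}$.

\noindent Moreover, if $\ga\in\Gamma$ is a cycle of $\om$ and $\om'=\om^\ga$, then

{\bf(ii)} $w_{\om'}(\Gamma)\le B^C$;

{\bf(iii)} $Q$ is not good for $\om'$.
\end{lemma}

To deduce the proposition, sum \eqref{rev} over $\ga\in\Gamma$ and over the good $\om$ with a prescribed orientation at $q_0$. For the conditional law, the lemma gives
$$B^{-C}\,\P(Q\text{ is good})\le B^C\,\P(Q\text{ is not good}).$$
This suffices when $C_0$ is large.

In the proof of the lemma, a quantity is called \emph{negligible} if it is at most $B^Cb^{-c}$. It is then arbitrarily small when $C_0$ is large.

\subsection{Calculus in a good square}
After rescaling, $\En_Q(v)\le B$, and each cell carries an energy at most $CB/b^2$. Applying \eqref{reg} to $\xi\cdot v$ on a central cell, for $\xi\in\R^2$, we find $cI\le\mathsf a\le2BI$. After adding a constant to $v$, we have
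\begin{equation}\label{close}
|v(x)-x|\le\epsilon\quad\text{and}\quad|\nabla_ev|\le\epsilon\quad\text{over }\mathsf D,\qquad\epsilon=C\sqrt{B/b}.
\end{equation}
Indeed, let $\bar v(x)$ be the average of $v$ over the square of side $b^{-1/2}$ centred at $x$. Then $|v-\bar v|\le C\sqrt{B/b}$ by \eqref{osc}. The cells cut by the boundary of this square form a fraction $O(b^{-1/2})$ of it, and $\langle|Dv|\rangle_q\le C\sqrt B$ on each cell by \eqref{reg}. So $|D\bar v-I|\le C\sqrt{B/b}$, and \eqref{close} follows.

The smooth test functions below are supported in $\{|x-x_0|\le\frac16\}$. Their compositions with $v$ are extended by $0$ outside $\mathsf D$. Since $\L v=0$, Taylor's formula gives
\begin{equation}\label{L1}
\sum_x|\L(\phi\circ v)(x)|\le CB\|\phi\|_{C^2}.
\end{equation}
Suppose that $|g|\le1$ and that $\sum_q\osc_{2q}g\le B^Cb$, the sum being over the cells. Replace $g$ and a smooth matrix function $\Theta$ by constants on each cell. This gives
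\begin{equation}\label{riemann}
\sum_{x\to y}g(x)\,\Theta(v(x)):(\nabla_{xy}v)^{\otimes2}=\int g\,\Theta:\mathsf a+O\big(B^Cb^{-1/2}\|\Theta\|_{C^1}\big).
\end{equation}

We also use the capacity $\capa(S,R)$ and the weights $m_R(\ga)$. Their definitions and properties are collected in Lemma \ref{markov} of the Appendix.

\subsection{Proof of Lemma \ref{flip}(i)}
Transposition does not change a determinant, so we may work with the reversed walk. Introduce the coordinates
$$z=1000\,\|\mathsf a\|^{1/2}\mathsf a^{-1/2}(x-x_0).$$
In them, $\mathsf a:\nabla^2$ is a multiple of the Laplacian $\Delta_z$. The change of variables and its inverse have norm at most $B$. The set $\{1\le|z|\le50\}$ lies in the annulus defining $\Gamma$. Write $\mathsf B(\xi,r)$ for $\{|z-\xi|<r\}$, and put $s=1/100$.

\emph{Claim.} If $|\xi|\le45$ and $|\xi'-\xi|=s$, then from any vertex of $\mathsf B(\xi,s/10)$ the reversed walk hits $\mathsf B(\xi',s/10)$ before leaving $\mathsf B(\xi,4s)$ with probability at least $c$.

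Let $g$ be this probability, as a function of the starting vertex. Lemma \ref{markov}(i), with $\psi=\phi\circ v$ for a cutoff $\phi$, and \eqref{L1} give $\En(g)\le B^C$. The estimate \eqref{osc} applies to $g$ on all cells, except for $O(b)$ cells near the boundaries of the two ellipses. By Cauchy--Schwarz, $g$ satisfies the hypothesis of \eqref{riemann}.

Let $\beta_r$ be the dilates of a smooth radial probability density in the variable $z$, positive exactly on $\{|z|<r\}$. Put $s'=b^{-1/20}$. For $|\zeta-\xi|\le s/2$, the equation
$$\Delta_z\Phi=\beta_{2s}(\cdot-\zeta)-\beta_{s'}(\cdot-\zeta)$$
has a radial solution $\Phi\ge0$ which vanishes outside $\mathsf B(\zeta,2s)$, with $\|\Phi\|_{C^3}\le B^Cb^{3/20}$. Since $\L^*g\le0$ on $\mathsf B(\xi,4s)$, we have $\langle g,\L(\Phi\circ v)\rangle\le0$. Expand to second order and use \eqref{close} and \eqref{riemann}. Up to a negligible error,
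$$g*\beta_{s'}(\zeta)\ge g*\beta_{2s}(\zeta).$$
The right side is at least an absolute constant $3c$, because $g=1$ on $\mathsf B(\xi',s/10)$.

The region $s/5\le|z-\xi|\le s/2$ contains $B^{-C}/s'$ disjoint concentric annuli of width $B^2s'$. One of them carries a negligible part of $\En(g)$. By \eqref{osc}, $g$ has negligible oscillation on $\mathsf B(\zeta,s')$ for every $\zeta$ on its middle circle. So $g\ge c$ on a band surrounding $\mathsf B(\xi,s/10)$. The maximum principle proves the claim.

By the claim, the reversed walk follows any fixed lattice polygonal line of mesh $s$ in $\{|z|\le45\}$, within distance $5s$, with probability bounded below. We draw two consequences from planarity, in the manner of \cite{YY}. Let $R$ be the set of vertices of $V$ outside $\mathsf B(0,50)$, including $\partial$.

First, the hitting distributions of $R$ from the vertices of $\mathsf B(0,6)$ have a common component of mass $c$. Indeed, let $h\ge0$ be coharmonic off $R$, and let $x,y\in\mathsf B(0,6)$. By the maximum principle, there is a path from $y$ to $R$ on which $h\ge h(y)$. With probability at least $c$, the trace of the reversed walk from $x$ surrounds $\mathsf B(0,7)$ before reaching $R$. It then meets this path, so $h(x)\ge c\,h(y)$.

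Second, start the reversed walk near $(5,0)$, and erase its cycles as they form. With probability at least $c$ it follows the line
$$(5,0),\ (2,0),\ (2,2),\ (-2,2),\ (-2,-2),\ (4,-2),\ (4,1).$$
Until it approaches $(4,0)$ along the last segment, the erased cycles have diameter less than $1/2$. The erased path therefore retains a piece running along the first segment. The walk has to hit this piece. When it first does so, it erases a cycle which surrounds the origin and lies in $\{1\le|z|<6\}$.

By Lemma \ref{markov}(ii), the weights $m_R(\ga)$ of such cycles sum to at least $c$. By Lemma \ref{markov}(iii) and the first consequence, $w(\ga)\ge c\,m_R(\ga)\capa(\ga,R)$ for each of them.

Finally, such a cycle meets a fraction at least $1/B$ of the rows of $Q$. A function equal to $1$ on $\ga$ and to $0$ on $R$ has variation at least $1$ along each of these rows. So \eqref{reg} and Lemma \ref{markov}(i) give $\capa(\ga,R)\ge cB^{-2}$. This proves (i).

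\subsection{Proof of Lemma \ref{flip}(ii)}
Let $S_1,S_2,S_3$ be the sets of vertices of the annulus lying over three of the four half-axes from $x_0$. Every cycle of $\Gamma$ meets all three. Let $R_l$ be the complement in $V$ of the $1/(2B)$-neighbourhood of $S_l$.

By Lemma \ref{markov}(iii), $w_{\om'}(\Gamma)$ is the expected number of cycles of $\Gamma$ erased from the excursions of $\om'$. Along an excursion, record the indices of the sets $S_l$ visited. Erasing a cycle deletes a block from this sequence. This never increases the number of changes of index, and it decreases that number if the block contains all three indices. Since each edge is crossed once on average,
$$w_{\om'}(\Gamma)\le\sum_{l=1}^3\capa_{\om'}(S_l,R_l).$$

Fix $l$. By \eqref{close}, there is $\phi$ with $\|\phi\|_{C^2}\le B^C$ such that $\psi=\phi\circ v$ equals $1$ on $S_l$ and $0$ on $R_l$. Let $g$ be the potential of Lemma \ref{markov}(i) for $\om'$, and let $\L'$ be the generator of $\om'$. Then
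$$\capa_{\om'}(S_l,R_l)=\tfrac12\En(g)=-\langle g,\L'\psi\rangle=-\langle g,\L\psi\rangle+\sum_{(x,y)\in\ga}(g(x)+g(y))\nabla_{xy}\psi .$$
The first term on the right is at most $B^C$, by \eqref{L1}.

The last summand is antisymmetric in $(x,y)$, and $\ga$ is a Jordan curve. Up to sign, the sum along $\ga$ is therefore the sum of the circulations around the enclosed faces. A circulation does not change when a constant is added to $g$. For a face of perimeter $t$, it is thus at most $Ct$ times the geometric mean of the energies of $g$ and $\psi$ on its boundary. Cauchy--Schwarz and the bound $\langle t^2\tr a_v\rangle_Q\le B$ now give
$$\En(g)\le B^C+B^C\En(g)^{1/2}.$$
This proves (ii).

\subsection{Proof of Lemma \ref{flip}(iii)}
Suppose that $Q$ is also good for $\om'$, with a function $v'$ normalized as in \eqref{close}. Let $\theta$ be the angular form $d\arg(x-x_0)/2\pi$, multiplied by a smooth radial cutoff. We take the cutoff equal to $1$ for $\frac1{2B}\le|x-x_0|\le\frac1{10}$, and supported in $\frac1{4B}\le|x-x_0|\le\frac18$. Thus $\|\theta\|_{C^2}\le B^C$. Write $d\theta=\sigma\,dx_1\wedge dx_2$. The support of $\sigma$ is at distance at least $1/(2B)$ from $\ga$. Set
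$$Y(\om,v)=\sum_{x\to y}\int_{[v(x),v(y)]}\theta ,$$
where the sum is over the edges of $\om$ in $\mathsf D$.

By \eqref{close}, the polygon $v(\ga)$ winds once around $x_0$, in the region where the cutoff equals $1$. Hence
\begin{equation}\label{two}
|Y(\om,v)-Y(\om',v)|=2 .
\end{equation}
We contradict this by showing that $Y(\om,v)$, $Y(\om',v')$ and $Y(\om',v)-Y(\om',v')$ are negligible.

Expand each integral in $Y(\om,v)$ at $v(x)$. The first order terms sum to $\sum_x\theta(v(x))\cdot\L v(x)=0$. By \eqref{riemann}, the second order terms sum to $\frac12\int\nabla\theta:\mathsf a=0$, up to a negligible error. The remainder is at most $B^C\epsilon$. The same argument applies to $Y(\om',v')$.

Put $h=v-v'$, so that $|h|\le2\epsilon$ over $\mathsf D$. Let $\chi\ge0$ be a cutoff equal to $1$ within distance $1/(8B)$ of the support of $\sigma$, and to $0$ beyond distance $1/(4B)$. Wherever $\chi\circ v\ne0$, the two orientations agree and both $v$ and $v'$ are harmonic. By \eqref{green} and \eqref{L1},
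\begin{align}\label{cacc}
\sum_{x\to y}\chi(v(x))|\nabla_{xy}h|^2&=\langle\chi\circ v,\L|h|^2\rangle\\
&=-\En(\chi\circ v,|h|^2)-\langle\L(\chi\circ v),|h|^2\rangle\le B^C\epsilon .\notag
\end{align}

Let $v_\tau=v'+\tau h$ for $0\le\tau\le1$, and extend $v_\tau$ and $h$ affinely along the edges. When we differentiate in $\tau$, the terms at the ends of the edges cancel, because $\om'$ is Eulerian. This leaves
$$\frac d{d\tau}Y(\om',v_\tau)=\sum_{e\in\om'}\Big(\int_e\sigma(v_\tau)\,h\Big)\wedge\nabla_ev_\tau ,$$
where $\int_e$ denotes the mean along $e$.

Replace each mean by the value at the tail of $e$. The sum becomes $\sum_x\sigma(v_\tau)\,h\wedge\L'v_\tau$, which is zero, since $v_\tau$ is harmonic wherever $\sigma(v_\tau)\neq0$. The error is at most
$$B^C\sum_e\big(\epsilon|\nabla_ev_\tau|+|\nabla_eh|\big)|\nabla_ev_\tau| ,$$
summed over edges whose tail satisfies $\chi\circ v=1$. By \eqref{cacc} it is at most $B^C\sqrt\epsilon$, which is negligible. This contradicts \eqref{two}. \qed

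\section{Proof of Theorem \ref{high}}

Here $\G=\Z^d$. For an antisymmetric function $\theta$ on the edges of $E$, set
$$X(\theta)=\sum_{x\to y}\theta(x,y),\qquad S=\sup_{\|\theta\|_2=1}\E X(\theta)^2\in[1,\infty).$$
Take for $\theta$ the gradient of a coordinate. Since the trails are oriented independently, $\E X(\theta)^2$ is the expected sum of the squares of that coordinate of $\mathsf r(s)$. Summing over the coordinates gives $\rho_1\le S$. We shall prove that $S\le CS^{2/d}$.

Subtracting from $\theta$ the gradient of a function supported in $\Lambda$ does not change $X=X(\theta)$. So we may assume that $\theta$ has zero divergence in $\Lambda$ and that $\|\theta\|_2\le1$. Write $\theta(\ga)$ for the sum of $\theta$ along a path $\ga$. Let $\Sigma$ be the sum, over the excursions $\eta$, of the mean of $\theta(\eta)^2$ given $\om$.

\emph{Step 1: $\E X^2\le\E\Sigma$.} In $-\L$, multiply the off-diagonal term of each edge $x\to y$ by $e^{\tau\theta(x,y)}$. Let $\mathcal D_R(\tau)$ be the determinant of the resulting matrix on $V\setminus R$. Forman's theorem \cite{For} states that
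$$\mathcal D_R(\tau)=\sum_{\mathcal C}F_\om\Big(R\cup\bigcup_{\ga\in\mathcal C}\ga\Big)\prod_{\ga\in\mathcal C}\big(1-e^{\tau\theta(\ga)}\big),$$
where $\mathcal C$ runs over the families of disjoint cycles of $\om$ avoiding $R$. Also, by the Schur complement formula at $\partial$,
$$\mathcal D_\emptyset(\tau)=\mathcal D_{\{\partial\}}(\tau)\big(-\tau X-\tfrac12\tau^2\Sigma+O(\tau^3)\big).$$
At first order this gives $X=\sum_\ga w_\om(\ga)\theta(\ga)$.

Put $\mu=\sum_{\ga\not\ni\partial}m_{\{\partial\}}(\ga)\theta(\ga)$. Reversing $\ga$ changes the sign of $\theta(\ga)$ and preserves $X-\theta(\ga)$. So Proposition \ref{law}(i) and (iii) give
$$\E X^2=\E\sum_\ga w_\om(\ga)\theta(\ga)^2,\qquad\E(\mu X)=\E\sum_{\ga\not\ni\partial}m_{\{\partial\}}(\ga)\theta(\ga)^2\ge0 .$$
For the same reason, the terms of order $\tau^2$ with two cycles cancel in the sum over $\om$. Comparing the second order terms, we find
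$$\E X^2=\E\Sigma-2\E(\mu X)\le\E\Sigma .$$

\emph{Step 2: a bound on $\Sigma$.} Let $f(x)=\sum_{x\to y}\theta(x,y)$ on $\Lambda$, and $f=0$ elsewhere. Along an excursion, the sum of $\theta$ splits into the first step, a martingale, and the sum of $f/d$ over the visited vertices. Each edge is crossed once on average, so
$$\Sigma\le C+C\langle f,h\rangle ,$$
where $-\L h=f$ on $\Lambda$ and $h=0$ elsewhere.

Let $\Delta$ be the lattice Laplacian of $\Z^d$. We have $\En(h)=2\langle f,h\rangle$ by \eqref{green}, and $\langle f,h\rangle^2\le\langle f,(-\Delta)^{-1}f\rangle\,\En(h)$. Thus
$$\langle f,h\rangle\le2\langle f,(-\Delta)^{-1}f\rangle=4\int_0^\infty\|p_t*f\|_2^2\,dt ,$$
where $p_t$ is the kernel of $e^{t\Delta}$.

Since $\theta$ has zero divergence, $\langle\phi,f\rangle=X(\bar\phi\,\theta)$ for every function $\phi$, where $\bar\phi(e)$ is the mean of $\phi\mathbf 1_\Lambda$ at the two ends of $e$. Apply the definition of $S$ with $\phi$ a translate of $p_t$, and sum over the translates:
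$$\E\|p_t*f\|_2^2\le S\|p_t\|_2^2\le CS\,t^{-d/2}.$$
We also have $\|p_t*f\|_2\le\|f\|_2\le C$. For $d\ge3$ we conclude that
$$S\le C+C\int_0^\infty\min(1,St^{-d/2})\,dt\le CS^{2/d}.\qed$$

\section{Appendix}

\subsection{Capacities and erased cycles}
Fix $\om$ and drop it from the notation. Let $S,R\subset V$ be disjoint and nonempty, with $\partial\in R$. Let $T_S,T_R$ be their hitting times. For a cycle $\ga$ of $\om$ avoiding $R$, define
$$\capa(S,R)=\sum_{x\in S}\sum_{x\to y}\mathrm P_y(T_R<T_S),\qquad m_R(\ga)=\frac{F(\ga\cup R)}{F(R)} .$$
The following facts are essentially standard; compare \cite[Chapter 9]{LL} and \cite{Kal}.

\begin{lemma}\label{markov}
{\bf(i)} Let $g$ be the probability that the reversed walk hits $S$ before $R$. For every $\psi$ equal to $1$ on $S$ and to $0$ on $R$,
$$\capa(S,R)=\tfrac12\En(g)=-\langle g,\L\psi\rangle .$$
The capacity is the same for the reversed walk.

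{\bf(ii)} In the chronological loop erasure of the walk from $x$ stopped on $R$, the cycle $\ga$ is erased $m_R(\ga)\mathrm P_x(T_\ga<T_R)$ times on average.

{\bf(iii)} If the hitting distributions of $R$ from the vertices of $\ga$ have a common component of mass $c$, then $w(\ga)\ge c\,m_R(\ga)\capa(\ga,R)$. Moreover, $w(\ga)$ is the expected number of times that $\ga$ is erased from the excursions.
\end{lemma}

\begin{proof}
(i) The quantity $-\langle g,\L\psi\rangle=-\langle\L^*g,\psi\rangle$ does not depend on $\psi$, since $\L^*g=0$ off $S\cup R$. For $\psi=\mathrm P_\cdot(T_S<T_R)$ it is the capacity. For $\psi=g$ it is $\frac12\En(g)$. For $\psi=\mathbf 1_S$ it is the capacity of the reversed walk.

(ii) Let $x_0=x,x_1,\dots,x_l$ be a self-avoiding path outside $R$. Consider the expected number of times at which the erased path equals this path and the walk next takes a given edge out of $x_l$. By a last-exit decomposition, it is the product over $i$ of $1/d_{x_i}$ times the expected number of visits to $x_i$, from $x_i$, before hitting $R\cup\{x_0,\dots,x_{i-1}\}$. By Cramer's rule this product is $F(R\cup\{x_0,\dots,x_l\})/F(R)$.

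The expected number of erasures of $\ga$ is therefore $\sum_\eta F(R\cup\ga\cup\eta)/F(R)$. Here $\eta$ runs over the self-avoiding paths from $x$ which avoid $R$ and end at their first vertex on $\ga$. By the same formula, $\sum_\eta F(R\cup\ga\cup\eta)/F(R\cup\ga)=\mathrm P_x(T_\ga<T_R)$.

(iii) Let $S$ be the vertex set of $\ga$, and write the Schur complement of $-\L$ on $S\cup R$ as
$$H=\begin{pmatrix}H_{11}&-H_{12}\\-H_{21}&H_{22}\end{pmatrix}.$$
Then $\det H_{11}=F(R)/F(S\cup R)$ and $\det H_{22}=F(S)/F(S\cup R)$. The entries of $H_{12}$ sum to $\capa(S,R)$. The rows and columns of $H$ sum to zero, so all its cofactors equal $F/F(S\cup R)$.

The matrix $\mathsf Q=H_{11}^{-1}H_{12}H_{22}^{-1}H_{21}$ is stochastic: it describes a passage from $S$ to $R$ and back. Replace $H_{12}$ by $yH_{12}$ and differentiate the determinant at $y=1$. We obtain
$$w(\ga)=\frac{m_R(\ga)\capa(\ga,R)}{\tau},\qquad\tau=\lim_{y\uparrow1}\frac{\det(I-y\mathsf Q)}{1-y}.$$
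Under the hypothesis, $\mathsf Q=c\,\mathbf 1\pi+\mathsf Q'$, where $\pi$ is a probability vector and $\mathsf Q'\ge0$ has row sums $1-c$. Then $\tau=\det(I-\mathsf Q')/c\le1/c$.

For $R=\{\partial\}$ we have $\tau=1$, and $\capa(\ga,\partial)$ is the expected number of excursions which hit $\ga$. The last assertion now follows from (ii).
\end{proof}

\subsection{The faces of $\G$: proof of Lemma \ref{faces}}\label{s-faces}
We may assume that $p<1$ and $\Lambda=\Lambda_L$. Condition on the oriented packing, so that the vertices are frozen independently.

Splitting a non-crossing vertex joins two diagonally opposite unit squares. These links form a graph $\mathcal F$ on the unit squares, and $\mathcal F$ is a forest. Indeed, a cycle of links gives a Jordan curve which crosses no edge and has edges on both sides. The complement of $\Lambda$ is connected and unbounded, so it lies outside the curve. The trails inside would then be closed.

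The faces of $\G$ are the trees formed by the frozen links. A face of perimeter at least $t$ contains at least $t/4$ unit squares. So it contains a path of $r=\lfloor\sqrt t/8\rfloor$ links starting from any of its squares. In the forest $\mathcal F$ such a path is determined by its ends, and at most $Ct$ of them start at the squares touching a given point $x$. Each is frozen with probability $(1-p)^r$. Hence
\begin{equation}\label{tail}
\P(t_x\ge t\mid\text{packing})\le Ce^{-c\sqrt t}.
\end{equation}

\emph{Regularity.} By \eqref{tail}, with probability tending to $1$ all the $t_x$ are at most $\log^3L$. The variables truncated at that value have bounded third moments, and their range of dependence is $O(\log^3L)$. Split them into independent classes and apply Hoeffding's inequality. With probability tending to $1$, we get $\sum_{x\in q}t_x^3\le C|q|$ for all squares $q$ of level $0$, and hence for their unions. In particular, the faces meeting $2q$ lie in $3q$.

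The two vertices over a frozen point lie on a common face. A face of perimeter $t$ carries at most $t$ such pairs. It therefore contributes to $\sum[f]$ at most $Ct^{3/2}$ times the square root of the energy of $f$ on its boundary. Also, $|Df|$ is bounded by the increments along the edges plus the jumps at their ends. Cauchy--Schwarz now gives \eqref{reg}.

\emph{The weighted energy.} Fix an edge $e\in E$ at $x$, a dyadic number $t$, and one of the above paths of $r$ links. Resample the freezing along this path, keeping $\om$. We obtain a graph $\G'$ with a harmonic function $u'$. The pair $(\G',u')$ has the law of $(\G,u)$, and it is independent of the event that the path is frozen in $\G$.

Suppose that the path is frozen and lies in a face of perimeter less than $2t$. Then $\G'$ is obtained from $\G$ by gluing some pairs of vertices, so we may view $u'$ as a function on $\G$. Over $\Lambda$, the function $\L u'$ vanishes except on the glued pairs, and it takes opposite values on the two vertices of a pair. These two vertices are joined along the boundary of the face. Let $\En'$ be the energy of $u'$ on the edges of $E$ within distance $t$ of $x$. By \eqref{green},
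$$\tfrac12\En(u-u')=\langle u-u',\L u'\rangle\le Cr\,\big(t\,\En(u-u')\big)^{1/2}\,(\En')^{1/2}.$$
Hence $|\nabla_eu|^2\le Ct^2\En'$.

Summing over the paths, we get
$$\E\big(|\nabla_eu|^2;\ t\le t_x<2t\big)\le Ce^{-c\sqrt t}\,\E\En' .$$
Multiply by $4t^2$ and sum over $t$ and $e$, using \eqref{tail} for the edges outside $E$. By Proposition \ref{law}(ii),
$$\E\sum_{x\in\Omega}t_x^2\tr a_u(x)\le C\,\E\En(u)+Cn\le CAn .$$
Markov's inequality completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{BEST} T. van Aardenne-Ehrenfest and N. G. de Bruijn. Circuits and trees in oriented linear graphs. \emph{Simon Stevin} 28, 1951.
\bibitem{AF} E. Acerbi and N. Fusco. Semicontinuity problems in the calculus of variations. \emph{Arch. Rational Mech. Anal.} 86, 1984.
\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.
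\bibitem{CJRS} C. Candu, J. L. Jacobsen, N. Read and H. Saleur. Universality classes of dense polymers and conformal sigma models. arXiv:0908.1081.
\bibitem{CHT} G. Cannizzaro, L. Haunschmid-Sibitz and F. Toninelli. $\sqrt{\log t}$-superdiffusivity for a Brownian particle in the curl of the 2d GFF. arXiv:2106.06264.
\bibitem{Cav} A. Cavallo, M. M\"uller, J. P. Wittmer, A. Johner and K. Binder. Single chain structure in thin polymer films: corrections to Flory's and Silberberg's hypotheses. arXiv:cond-mat/0412373.
\bibitem{For} R. Forman. Determinants of Laplacians on graphs. \emph{Topology} 32, 1993.
\bibitem{JRS} J. L. Jacobsen, N. Read and H. Saleur. Dense loops, supersymmetry, and Goldstone phases in two dimensions. \emph{Phys. Rev. Lett.} 90, 090601, 2003.
\bibitem{Kal} S. L. Kalpazidou. \emph{Cycle Representations of Markov Processes}. Springer, 1995.
\bibitem{KT} G. Kozma and B. T\'oth. Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices. \emph{Ann. Probab.} 45, 2017.
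\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LSW} G. F. Lawler, O. Schramm and W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.
\bibitem{MNR} M. J. Martins, B. Nienhuis and R. Rietman. Intersecting loop model as a solvable super spin chain. \emph{Phys. Rev. Lett.} 81, 504, 1998.
\bibitem{PP} R. G. Petschek and P. Pfeuty. \emph{Phys. Rev. Lett.} 58, 1987.
\bibitem{ST} C. Sabot and L. Tournier. Reversed Dirichlet environment and directional transience of random walks in Dirichlet environment. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 47, 2011.
\bibitem{SJ} A. N. Semenov and A. Johner. Theoretical notes on dense polymers in two dimensions. \emph{Eur. Phys. J. E} 12, 2003.
\bibitem{TV} B. T\'oth and B. Valk\'o. Superdiffusive bounds on self-repellent Brownian polymers and diffusion in the curl of the Gaussian free field in $d=2$. \emph{J. Stat. Phys.} 147, 2012.
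\bibitem{YY} A. Yadin and A. Yehudayoff. Loop-erased random walk and Poisson kernel on planar graphs. \emph{Ann. Probab.} 39, 2011.
\end{thebibliography}

\end{document}
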